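\documentclass{llncs}
\usepackage{amsmath,amssymb}
\let\doendproof\endproof
\renewcommand\endproof{~\hfill$\square$\doendproof}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\dec}{\operatorname{dec}}

\title{Visibility Graphs Have No Implicit Representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
An \emph{implicit representation} of a class of graphs gives each vertex of an $n$-vertex graph a label of $O(\log n)$ bits, so that adjacency can be decided from two labels alone. We prove that the visibility graphs of simple polygons have no such representation: they need labels of $\Omega(\log^2 n/\log\log n)$ bits, and labels of $O(\log^2 n)$ bits suffice. Their induced subgraphs therefore form an explicit geometric counterexample to the implicit graph conjecture.
\end{abstract}

\section{Introduction}

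Adjacency labeling is a way of storing a graph without a central data structure: each vertex carries a short bit string, and the strings of two vertices tell whether they are adjacent. A class of graphs has an \emph{implicit representation} if $O(\log n)$ bits per vertex are enough for its $n$-vertex members. Such a class must be \emph{factorial}, meaning that it has $2^{O(n\log n)}$ members on $n$ vertices. Kannan, Naor, and Rudich~\cite{KNR} asked whether every hereditary factorial class has an implicit representation, and the positive answer became known as the implicit graph conjecture~\cite{Spinrad}. Hatami and Hatami~\cite{HH} refuted it, and Bonnet et al.~\cite{BDSZZ} refuted it for classes closed under taking subgraphs. Both counterexamples are generated by randomly chosen graphs. To our knowledge, no superlogarithmic lower bound has been published for a naturally defined hereditary factorial class.

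Visibility graphs of polygons are a long-standing test case for compact representation~\cite{Spinrad}. Agarwal et al.~\cite{AAAS} covered their edges by complete bipartite graphs of total size $O(n\log^3 n)$, and Cardinal and Yuditsky~\cite{CY} gave a combinatorial analogue of this result. The shortest labels known to us, due to Cardinal and Sharir~\cite{CS}, have $O(\log^3 n)$ bits. Are $O(\log n)$ bits enough?

Formally, an \emph{$\ell$-bit labeling scheme} for a family of graphs, with $\ell\ge1$, is a function $\dec\colon\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1\}$ with the following property. Every graph in the family has a vertex labeling $L$ such that distinct vertices $u,v$ are adjacent exactly when $\dec(L(u),L(v))=1$. The decoder may depend on the number of vertices, and we place no limit on its running time. The \emph{visibility graph} of a simple polygon joins two of its vertices when the segment between them lies in the closed polygon. A \emph{terrain} is a polygonal chain whose vertices have increasing abscissas, and two of its vertices see each other when no intermediate vertex lies above the segment between them.

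\paragraph{Contribution}
Our terminology follows the \emph{strict confluent drawings} of Eppstein, Holten, L\"offler, N\"ollenburg, Speckmann, and Verbeek~\cite{SCD}, which describe a dense graph by paths that merge at junctions. When the vertices lie on a circle, each junction has a \emph{funnel}, a pair of intervals that determines which edges use it, and funnels can be found from nearest neighbors along the circle. \emph{Strictness} requires that no pair of vertices be accounted for twice.

A similar structure appears in the non-edges of a visibility graph. Shortest paths in a polygon merge at reflex vertices, which play the role of junctions, and their funnels lead to short labels. For the lower bound we build a strict system of junctions, in which each critical line of sight touches exactly one junction and each junction touches exactly one such line. Strictness lets us perturb the junctions independently, at many scales at once. A separate entropy argument shows that the labels must pay for each scale.

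Our results are as follows.
\begin{itemize}
\item Visibility graphs of $n$-vertex simple polygons need labels of $\Omega(\log^2 n/\log\log n)$ bits. This holds already for terrains, and for polygons that are both monotone and star-shaped.
\item The induced subgraphs of visibility graphs form a hereditary factorial class with no implicit representation. So do the terrain-like graphs, which are defined by one rule on four ordered vertices.
\item Both classes have labels of $O(\log^2 n)$ bits.
\end{itemize}

Three further ingredients have precedents. Our strict systems have $\Theta(m\log m)$ segments with $m$ endpoints on their lower envelope, which Matou\v{s}ek and Valtr~\cite{MV} showed to be possible; we also need a compatible motion of the endpoints. Conditioning on a few samples to weaken correlations is a method of Montanari~\cite{Montanari} and of Raghavendra and Tan~\cite{RT}. Charging separately for epochs of geometrically growing size goes back to Fredman and Saks~\cite{FS}.

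\section{Preliminaries}

All logarithms are binary, except for $\ln$. We use standard facts about shortest paths in a simple polygon~\cite{GHLST,LP}: they are unique, they turn only at vertices, every locally shortest path is shortest, and the shortest paths from a common source do not cross. In particular, two vertices see each other exactly when their shortest path has no turn. The first lemma describes the funnels of a vertex at which paths turn.

\begin{lemma}\label{lem:funnel}
Let $a,a',z,d',d$ be vertices of a simple polygon in counterclockwise order, distinct except that possibly $a=a'$ or $d=d'$. If the shortest path from $a$ to $d$ turns at $z$, then so does the shortest path from $a'$ to $d'$.
\end{lemma}

\begin{proof}
For a vertex $v\ne z$, let $\theta(v)$ be the angle from the boundary edge that leaves $z$ counterclockwise to the first segment of the shortest path from $z$ to $v$, measured through the interior. These paths do not cross, so $\theta$ is nondecreasing as $v$ runs counterclockwise from the successor of $z$ to its predecessor. The union of the shortest paths from $z$ to $u$ and to $v$ is a locally shortest path with a turn at $z$ exactly when $|\theta(u)-\theta(v)|>\pi$. The lemma follows from $\theta(a')-\theta(d')\ge\theta(a)-\theta(d)>\pi$.
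\end{proof}

A graph on $\{1,\dots,m\}$ is \emph{terrain-like}~\cite{AFKS}, or \emph{capped}~\cite{DKMW}, if whenever $a<b<c<d$ and both $ac$ and $bd$ are edges, $ad$ is also an edge. We use the same name for a graph that has such a numbering. This class is hereditary, and it is well known to contain the visibility graphs of terrains~\cite{AFKS}.

\begin{lemma}\label{lem:unroll}
Let $G$ be an induced subgraph of the visibility graph of a simple polygon, with its vertices numbered $1,\dots,m$ counterclockwise. There is a terrain-like graph $G^*$ on $\{1,\dots,2m\}$ such that $u<v$ are adjacent in $G$ exactly when both $\{u,v\}$ and $\{v,u+m\}$ are edges of $G^*$.
\end{lemma}

\begin{proof}
Let $u$ and $u+m$ denote the same polygon vertex. Make $a<d$ non-adjacent in $G^*$ exactly when $d-a<m$ and the shortest path from $a$ to $d$ turns at a polygon vertex $z$ on the open counterclockwise boundary chain from $a$ to $d$. Every turn of a shortest path is on one of the two chains between its ends, which gives the description of $G$.

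Suppose that $a<b<c<d$ and that $ad$ is a non-edge, witnessed by $z$. Then $z$ is strictly between $a$ and $c$, or strictly between $b$ and $d$. By Lemma~\ref{lem:funnel}, $ac$ or $bd$ is a non-edge.
\end{proof}

\begin{lemma}\label{lem:factorial}
The terrain-like graphs, and the induced subgraphs of visibility graphs of simple polygons, are factorial classes.
\end{lemma}

\begin{proof}
Froese and Renken~\cite{FR} give a bijection between the terrain-like graphs on $\{1,\dots,m\}$ and a set of permutations of $2m$ elements, the Dumont derangements of the second kind. Allowing for the choice of numbering, the first class has at most $m!\,(2m)!$ members on a given set of $m$ vertices. By Lemma~\ref{lem:unroll}, the second has at most $m!\,(4m)!$.
\end{proof}

\section{Label Complexity}

The hard graphs consist of $2^k$ ordered groups of vertices, one for each vertex of the $k$-dimensional cube. Two groups that are neighbors in the cube are joined according to a threshold, which is shifted up or down at each of $D$ scales. We first show that such graphs need labels of $\Omega(kD)$ bits, and then realize them in a terrain.

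Throughout, a \emph{cube edge} is written $e=xy$, where $y\in\{0,1\}^k$ is obtained from $x$ by changing one $0$ to a $1$.

\subsection{Offset Graphs}

Let $k\ge2$, let $D\ge2$ be even, and put $B=kD^2$ and $[B]=\{1,\dots,B\}$. A \emph{sign assignment} gives a value $b(e,\sigma)\in\{-1,+1\}$ to each cube edge $e$ and each string $\sigma$ over $[B]$ of length less than $D$. The \emph{level} of this sign is $|\sigma|+1$. For a string $s$ over $[B]$ of length at most $D$, let $\varphi_e(s)$ be the string of the same length with digits
\[
\varphi_e(s)_j=s_j+b(e,s_1\dots s_{j-1})\in\{0,\dots,B+1\}.
\]
Strings of equal length are compared lexicographically.

An \emph{offset graph} for $b$ is a graph on $\{0,1\}^k\times[B]^D$ such that, for every cube edge $e=xy$, the vertices $(x,s)$ and $(y,s')$ are adjacent if $s'>\varphi_e(s)$ and non-adjacent if $s'<\varphi_e(s)$. All other pairs are unconstrained.

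We need one information-theoretic tool. We write $H$ for Shannon entropy, and all random variables take finitely many values. Fix a function $\dec\colon\{0,1\}^\ell\times\{0,1\}^\ell\to\{0,1\}$ and a finite index set $\mathcal P$. Let $R$ be a random variable that determines a distribution $\mu_P$ on $\{0,1\}^\ell$ for each $P\in\mathcal P$, and let $W$ be another random variable.

A \emph{sample} is a vector $Y=(Y_P)_{P\in\mathcal P}$ in which $Y_P$ is drawn from $\mu_P$. Given $R$, all coordinates of all samples are independent of each other and of $W$. A \emph{test} consists of a bit $\beta$ determined by $R$, a fixed index $P$, and an index $Q\ne P$ determined by $W$. We require that, with probability one, $\dec(\lambda,\lambda')=\beta$ for all $\lambda$ in the support of $\mu_P$ and all $\lambda'$ in the support of $\mu_Q$.

The next lemma says that the information revealed by the tests can be charged to individual labels. We prove it in Appendix~\ref{app:sampling}, using the chain rule and Fano's inequality.

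\begin{lemma}\label{lem:sampling}
Let $\beta_1,\dots,\beta_q$ be the bits of $q$ tests, let $T=16\ell$, and let $Y,Y^1,\dots,Y^T$ be samples. Then
\[
\sum_{P\in\mathcal P}\Bigl(H(Y_P\mid W)-H(Y_P\mid W,Y^1,\dots,Y^T)\Bigr)\ \ge\ H(\beta_1,\dots,\beta_q\mid W)-\frac q2 .
\]
\end{lemma}

\begin{lemma}\label{lem:offset}
If a family of graphs contains an offset graph for every sign assignment, then every $\ell$-bit labeling scheme for the family has $\ell\ge kD/32$.
\end{lemma}

\begin{proof}
Suppose that $\ell<kD/32$, and let $T=16\ell$. For each sign assignment, fix an offset graph in the family and a labeling of it. Let $R=b$ be a uniformly random sign assignment.

For $\sigma\in[B]^j$, the \emph{block} $(x,\sigma)$ consists of the vertices $(x,s)$ such that $s$ begins with $\sigma$. Its \emph{depth} is $j$, and there are $m_j=2^kB^j$ blocks of this depth. For a block $P$, let $\mu_P$ be the distribution of the label of a uniformly random vertex of $P$. For each $j=2,4,\dots,D$, draw $T$ samples indexed by the blocks of depth $j$. Let $Y_P$ denote one further draw from $\mu_P$.

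For even $j\ge2$, let $V_j$ consist of all signs of level less than $j$ and all samples of depth less than $j$. Let $W_j$ consist of $V_j$ and the samples of depth $j$, and let $W_0$ be empty. For even $j\ge0$ define
\[
\Phi_j=\frac1{m_j}\sum_{P\text{ of depth }j}H(Y_P\mid W_j),
\]
so that $0\le\Phi_j\le\ell$. We show that $\Phi_j\le\Phi_{j-2}-k/16$ for each even $j\ge2$. Summing these $D/2$ inequalities gives the contradiction $\ell\ge kD/32$.

First, $V_j$ includes $W_{j-2}$, and the distribution of a block of depth $j-2$ is the uniform mixture of the distributions of its sub-blocks of depth $j$. Conditioning does not increase entropy, and entropy is concave, so
\begin{equation}\label{eq:refine}
\frac1{m_j}\sum_{P\text{ of depth }j}H(Y_P\mid V_j)\le\Phi_{j-2}.
\end{equation}

Next, fix a digit $i\in[B]$, and let $\mathcal P_i$ be the set of the $m_{j-1}$ blocks of depth $j$ whose last digit is $i$. Call $\sigma\in[B]^{j-1}$ \emph{inner} if none of its digits is $1$ or $B$; in that case $\varphi_e(\sigma)\in[B]^{j-1}$ for every $e$. Since $B\ge4D$, at least half of the strings are inner. For each cube edge $e=xy$ and each inner $\sigma$, consider the blocks
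\[
P=(x,\sigma i)\qquad\text{and}\qquad Q=(y,\varphi_e(\sigma)\,i).
\]
Both belong to $\mathcal P_i$, and $Q$ is determined by $V_j$. If $(x,s)\in P$ and $(y,s')\in Q$, then $\varphi_e(s)$ and $s'$ agree in their first $j-1$ digits, and their next digits are $i+b(e,\sigma)$ and $i$. Hence these vertices are adjacent exactly when $b(e,\sigma)=-1$, and we have a test for this sign. The number of tests is
\[
q\ \ge\ k2^{k-1}\cdot B^{j-1}/2\ =\ km_{j-1}/4 .
\]

The tested signs are distinct signs of level $j$, so they have entropy $q$ given the signs in $V_j$. The samples in $V_j$ consist of at most
\[
T\ell\cdot2m_{j-2}=\frac{32\ell^2}{B}\,m_{j-1}<\frac{k}{32}\,m_{j-1}<\frac q4
\]
bits. Thus the tested signs have entropy at least $3q/4$ given $V_j$. Apply Lemma~\ref{lem:sampling} to $\mathcal P_i$ with $W=V_j$. Since $W_j$ includes $V_j$ and $T$ samples for $\mathcal P_i$, we obtain
\[
\sum_{P\in\mathcal P_i}\bigl(H(Y_P\mid V_j)-H(Y_P\mid W_j)\bigr)\ge\frac q4\ge\frac{k}{16}\,m_{j-1}.
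\]
Summing over $i$, dividing by $m_j$, and using~\eqref{eq:refine} gives $\Phi_j\le\Phi_{j-2}-k/16$.
\end{proof}

\subsection{Strict Frames}

We will place the vertices of an offset graph on a parabola, and we refer to the point $(t,t^2)$ by its abscissa $t$. For $u<X<v$, the height above the parabola of the chord from $u$ to $v$ at abscissa $X$ is
\begin{equation}\label{eq:height}
(X-u)(v-X).
\end{equation}
We say that this chord \emph{spans} $X$.

A \emph{$k$-frame} assigns to each $x\in\{0,1\}^k$ a \emph{position} $t_x$ and a \emph{speed} $w_x>0$, such that the positions are distinct and $t_x<t_y$ for every cube edge $xy$. A cube edge $e=xy$ is drawn as the chord from $t_x$ to $t_y$. Its \emph{pivot} is the unique $p_e\in(t_x,t_y)$ with
\begin{equation}\label{eq:pivot}
\frac{w_x}{p_e-t_x}=\frac{w_y}{t_y-p_e},\qquad\text{that is,}\qquad p_e=\frac{w_xt_y+w_yt_x}{w_x+w_y}.
\end{equation}
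The \emph{junction} of $e$ is the point of its chord with abscissa $p_e$. If the endpoints move at their assigned speeds, then to first order the chord rotates about its junction.

A frame is \emph{strict} if no pivot equals a position, and the junction of each cube edge $e$ lies strictly below every other chord of the frame that spans $p_e$. Strictness is preserved by sufficiently small changes of the positions and speeds. By~\eqref{eq:height}, it is also preserved by adding a constant to all positions.

\begin{lemma}\label{lem:frame}
For every $k\ge0$ there is a strict $k$-frame.
\end{lemma}

\begin{proof}
For $k=0$ a single point suffices. Given a strict $k$-frame, let $g$ be large and put
\[
F(t)=g+t+4t^2/g .
\]
Give $x0$ the position $t_x$ and speed $w_x$, and give $x1$ the position $F(t_x)$ and speed $F'(t_x)w_x$. As $g\to\infty$, the second copy, translated by $-g$, converges to the first. So for large $g$ each copy is strict, and the second lies entirely to the right of the first.

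The new chords join $t$ to $F(t)$, for each old position $t$. The pivot of such a chord is
\[
p(t)=\frac{F(t)+F'(t)\,t}{1+F'(t)}=\frac{g+2t+12t^2/g}{2+8t/g}=\frac g2-t+O(1/g).
\]
It lies between the two copies, so it is not a position, and only new chords span it. At this abscissa the new chord starting at $t'$ has height
\begin{align*}
(p(t)-t')(F(t')-p(t))&=\frac{g^2}4-(t+t')^2+2t'^2+O(1/g)\\
&=\frac{g^2}4-2t^2+(t-t')^2+O(1/g).
\end{align*}
For large $g$, this has a strict minimum among the old positions at $t'=t$, as required.

Finally, consider a pivot of one of the two copies and a new chord that spans it. The distance from the pivot to one end of the chord stays bounded away from zero, and its distance to the other end tends to infinity. So the height of the chord there tends to infinity, while the height of the junction stays bounded.
\end{proof}

A strict confluent drawing has only linearly many junctions~\cite{SCD}. A strict frame with $m$ positions has $\frac12m\log m$, since lines of sight may cross freely. This logarithm becomes the extra factor in our lower bound.

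\subsection{Terrains}

We now replace each position of a strict frame by a small cluster of vertices, and each junction by a small cluster of peaks.

\begin{lemma}\label{lem:terrain}
For every sign assignment $b$ there is a terrain with $(1+k/2)\,2^kB^D$ vertices whose visibility graph contains an offset graph for $b$ as an induced subgraph.
\end{lemma}

\begin{proof}
Fix a strict $k$-frame. Let $0<\varepsilon<1$ be a parameter, to be chosen sufficiently small.

\smallskip\noindent\emph{Strings as numbers.}
Put $c_1=\varepsilon/(2B+2)$ and $c_{j+1}=\varepsilon c_j^2/16$. For $s\in\{0,\dots,B+1\}^D$ let $r(s)=\sum_js_jc_j\in[0,\varepsilon]$. If $s<s'$ first differ in digit $j$, then
\[
r(s')-r(s)\ge c_j-2(B+1)c_{j+1}\ge c_j/2 ,
\]
so $r$ is strictly increasing. For $s\in[B]^D$ let $\delta_e(s)=r(\varphi_e(s))-r(s)\in[-\varepsilon,\varepsilon]$. If $s$ and $s'$ first differ in digit $j$, they use the same signs at levels $1,\dots,j$. Hence
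\begin{equation}\label{eq:flat}
|\delta_e(s')-\delta_e(s)|\le4c_{j+1}=\varepsilon c_j^2/4\le\varepsilon\,(r(s')-r(s))^2 .
\end{equation}

\smallskip\noindent\emph{Vertices.}
Let $\gamma_e>0$ be the common value of the two ratios in the first equation of~\eqref{eq:pivot}, and fix $A>\max_e\gamma_e$. Writing $|x|$ for the number of ones in $x$, let
\[
\psi_x(r)=t_x+w_x\,(r+A|x|r^2).
\]
This function is increasing on $[0,\varepsilon]$, and we call $\psi_x([0,\varepsilon])$ the \emph{cluster} of $x$. Place the vertex $(x,s)$ on the parabola at $\psi_x(r(s))$. For a cube edge $e=xy$ and $s\in[B]^D$, the \emph{threshold chord} of $(e,s)$ joins $\psi_x(r(s))$ to $\psi_y(r(\varphi_e(s)))$.

\smallskip\noindent\emph{Peaks.}
The natural logarithm of the height of this chord at $X$ is $\Lambda_e(X,r(s),\delta_e(s))$, where
\[
\Lambda_e(X,r,\delta)=\ln\bigl(X-\psi_x(r)\bigr)+\ln\bigl(\psi_y(r+\delta)-X\bigr).
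\]
The function $\Lambda_e$ does not depend on $\varepsilon$. At the point $(p_e,0,0)$ it satisfies
\begin{align*}
\partial_r\Lambda_e&=-\gamma_e+\gamma_e=0,\\
\partial_X\partial_r\Lambda_e&=\frac{w_x}{(p_e-t_x)^2}+\frac{w_y}{(t_y-p_e)^2}>0,\\
\partial_r^2\Lambda_e&=2A\gamma_e(|y|-|x|)-2\gamma_e^2=2\gamma_e(A-\gamma_e)>0 .
\end{align*}
By the implicit function theorem there is a continuous function $X_e(r,\delta)$, defined near $(0,0)$, with $X_e(0,0)=p_e$ and $\partial_r\Lambda_e=0$ at $(X_e(r,\delta),r,\delta)$. The \emph{peak} of $(e,s)$ is the point of its threshold chord with abscissa $X_e(r(s),\delta_e(s))$.

We claim that, for small $\varepsilon$, every peak lies strictly below every other threshold chord that spans its abscissa. As $\varepsilon\to0$, the clusters, threshold chords, and peaks converge to the positions, chords, and junctions of the frame. Strictness therefore gives the claim for a peak and a chord that belong to different cube edges. It also ensures that no peak has its abscissa in a cluster, and we may assume that the clusters are disjoint.

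For a single cube edge $e$, choose a box around $(p_e,0,0)$ and constants $\alpha,C>0$, all independent of $\varepsilon$, such that $\partial_r^2\Lambda_e\ge2\alpha$ and $|\partial_\delta\Lambda_e|\le C$ in the box. Let $(r,\delta)$ and $(r',\delta')$ be the parameters of distinct strings $s$ and $s'$, and let $X=X_e(r,\delta)$. For small $\varepsilon$ all these values lie in the box, and Taylor's theorem and~\eqref{eq:flat} give
\begin{align*}
\Lambda_e(X,r',\delta')-\Lambda_e(X,r,\delta)&\ge\alpha(r'-r)^2-C|\delta'-\delta|\\
&\ge(\alpha-C\varepsilon)(r'-r)^2>0 .
\end{align*}
This proves the claim. In particular, no two peaks have the same abscissa, since each would be below the other.

\smallskip\noindent\emph{Visibility.}
Join the $2^kB^D$ vertices on the parabola and the $k2^{k-1}B^D$ peaks from left to right, forming a terrain. Only peaks can block a chord of the parabola. Let $e=xy$ be a cube edge, let $u$ and $v$ be the abscissas of $(x,s)$ and $(y,s')$, and let $v^*$ be the right end of the threshold chord of $(e,s)$. Both $v$ and $v^*$ are in the cluster of $y$, so the chords $uv$ and $uv^*$ span the same peaks.

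If $s'>\varphi_e(s)$, then $v>v^*$. By~\eqref{eq:height}, $uv$ is then higher than $uv^*$ at each of these peaks, so it passes strictly above all of them, and the two vertices see each other. If $s'<\varphi_e(s)$, then $v<v^*$, and $uv$ passes strictly below the peak of $(e,s)$.
\end{proof}

The visibilities that we need are given by strict inequalities, so the terrain may be perturbed into general position. Appending vertices at its right end does not affect them. One further vertex, placed high enough above the terrain, closes it into a polygon that is monotone and is star-shaped from the new vertex. This does not change the visibilities among the terrain vertices.

To complete the argument, let $n$ be large and choose
\[
k=\Bigl\lfloor\frac{\log n}2\Bigr\rfloor,\qquad D=2\Bigl\lfloor\frac{\log n}{16\log\log n}\Bigr\rfloor .
\]
Then $B=kD^2\le\log^3n$ and $B^D\le n^{3/8}$. The terrains of Lemma~\ref{lem:terrain} thus have at most $(1+k/2)\,n^{7/8}<n$ vertices, and they extend to terrains or polygons with exactly $n$ vertices. A labeling scheme for these also labels their induced subgraphs, so by Lemma~\ref{lem:offset} it uses at least $kD/32$ bits.

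\begin{theorem}\label{thm:lower}
Every labeling scheme for the visibility graphs of $n$-vertex terrains, or of $n$-vertex monotone star-shaped polygons, uses $\Omega(\log^2n/\log\log n)$ bits.
\end{theorem}

Together with Lemma~\ref{lem:factorial}, this gives the following.

\begin{corollary}
The induced subgraphs of visibility graphs of simple polygons, and the terrain-like graphs, are hereditary factorial classes with no implicit representation.
\end{corollary}

\section{Short Labels}

The funnels of a confluent drawing are detected in~\cite{SCD} from a table of nearest neighbors along the circle. For terrain-like graphs, a logarithmic number of entries of a similar table per vertex determines all adjacencies. Given a terrain-like graph on $\{1,\dots,m\}$, we proceed as follows.

\begin{enumerate}
\item Halve $\{1,\dots,m\}$ recursively, forming a binary tree of intervals of depth $\lceil\log m\rceil$.
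\item In the label of $u$, store $m$ and $u$. For each non-leaf interval that contains $u$, also store the neighbor of $u$ that is nearest to $u$ in the other half of the interval, or a symbol saying that there is none.
\item Given the labels of $u<v$, find the interval whose halves separate them. Read the entries $u'$ and $v'$ that $u$ and $v$, respectively, store for this interval.
\item Report an edge exactly when both entries exist and at least one of the following holds: (i)~$v=u'$; (ii)~$u=v'$; (iii)~$u<v'$ and $u'<v$.
\end{enumerate}

The labels have $O(\log^2m)$ bits. If $uv$ is an edge, then both entries exist, with $u'\le v$ and $u\le v'$, so one of the three conditions holds. Conversely, conditions (i) and (ii) name an edge directly. Under condition (iii) we have $u<v'<u'<v$, and both $uu'$ and $v'v$ are edges, so $uv$ is an edge as well.

For an induced subgraph $G$ of a polygon visibility graph, we give the vertex $u$ the labels of $u$ and $u+m$ in the graph $G^*$ of Lemma~\ref{lem:unroll}. Two queries in $G^*$ then decide adjacency in $G$.

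\begin{theorem}\label{thm:upper}
The $n$-vertex terrain-like graphs, and the $n$-vertex induced subgraphs of visibility graphs of simple polygons, have labeling schemes with $O(\log^2n)$ bits.
\end{theorem}

\section{Conclusions}

Visibility graphs have no implicit representation, and Theorems~\ref{thm:lower} and~\ref{thm:upper} determine their optimal label size to within a factor of $O(\log\log n)$. We have not closed this gap. In our construction it comes from the polylogarithmic base $B$, which keeps most offset strings in range and keeps the samples of one scale from revealing the signs of the next.

Our lower bound also depends on having many more peaks than vertices in the offset graph. It therefore does not apply directly to classes in which each adjacency is decided by a constant number of real parameters of the two vertices. Do the intersection graphs of disks, or of line segments, have an implicit representation?

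\appendix

\section{Sampling and Entropy}\label{app:sampling}

We prove Lemma~\ref{lem:sampling}, using standard properties of entropy and of mutual information $I$~\cite{CT}. Assume $q\ge1$, write $\beta=(\beta_1,\dots,\beta_q)$, and let $P_\tau,Q_\tau$ be the indices of the $\tau$th test. Draw one more sample $Y^{T+1}$, and put $U_t=(W,Y^1,\dots,Y^t)$. For $t\ge1$ the variable $U_t$ determines every $Q_\tau$, and it determines $\beta$, because the tests can be evaluated on $Y^1$.

\paragraph{Weakening the correlations}
For each $P$, the chain rule gives
\[
\sum_{t=1}^{T}I(Y_P;Y^{t+1}\mid U_t)=H(Y_P\mid U_1)-H(Y_P\mid U_{T+1})\le\ell .
\]
We may therefore fix $t\in\{1,\dots,T\}$ with
\begin{equation}\label{eq:pin}
\frac1q\sum_{\tau=1}^qI(Y_{P_\tau};Y^{t+1}\mid U_t)\le\frac\ell T=\frac1{16}.
\end{equation}

\paragraph{Independent labels pass most tests}
Using $U_t$ and fresh randomness, draw a vector $Z=(Z_P)$ whose coordinates are independent given $U_t$, with $Z_P$ following the conditional distribution of $Y_P$ given $U_t$. Let $\eta_\tau$ be the probability that $\dec(Z_{P_\tau},Z_{Q_\tau})\ne\beta_\tau$.

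Condition on a value $u$ of $U_t$. This fixes $\beta_\tau$ and the distinct indices $P=P_\tau$ and $Q=Q_\tau$. The pair $(Y_P,Y^{t+1}_Q)$ decodes to $\beta_\tau$ with probability one, and the product of its two marginal distributions is the distribution of $(Z_P,Z_Q)$. Let $\rho$ be the probability that the latter pair decodes to $\beta_\tau$. Mutual information is the relative entropy between a joint distribution and the product of its marginals. Applying the data processing inequality to the event of decoding correctly, we get
\[
I(Y_P;Y^{t+1}\mid U_t=u)\ \ge\ I(Y_P;Y^{t+1}_Q\mid U_t=u)\ \ge\ \log(1/\rho)\ \ge\ 1-\rho .
\]
Averaging over $u$ and $\tau$ and using~\eqref{eq:pin}, we find that the mean of the $\eta_\tau$ is at most $1/16$.

\paragraph{Charging the labels}
The guess $\dec(Z_{P_\tau},Z_{Q_\tau})$ is a function of $W$ and $Z$. By Fano's inequality and the concavity of the binary entropy function $h$,
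\[
H(\beta\mid W,Z)\le\sum_\tau h(\eta_\tau)\le q\,h(1/16)<q/2 .
\]
Since $U_t$ determines $\beta$, and the coordinates of $Z$ are independent given $U_t$,
\begin{align*}
H(\beta\mid W)-q/2&\le I(Z;\beta\mid W)\le I(Z;U_t\mid W)\\
&=H(Z\mid W)-\sum_PH(Z_P\mid U_t)\\
&\le\sum_P\bigl(H(Z_P\mid W)-H(Z_P\mid U_t)\bigr).
\end{align*}
The pairs $(Z_P,U_t)$ and $(Y_P,U_t)$ have the same distribution, so we may replace each $Z_P$ by $Y_P$ in the last sum. Finally, $H(Y_P\mid U_T)\le H(Y_P\mid U_t)$, which gives the lemma.\hfill$\square$

\end{document}
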